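\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\Hs}{\mathcal H^s_\infty}
\newcommand{\Hb}{\mathcal H^\beta_\infty}
\newcommand{\Ms}{\mathcal M_s}
\newcommand{\Is}{\mathcal I_s}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Mu}{Mu}
\DeclareMathOperator*{\essinf}{ess\,inf}

\title[The $C_p$ conjecture and distance weights]{Muckenhoupt's $C_p$ conjecture,\\ Riesz potentials and distance weights}
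\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{42B20, 42B25 (28A78, 31B15)}
\keywords{Muckenhoupt weight, $C_p$ condition, Coifman--Fefferman inequality, Riesz potential, distance function, weak porosity}

\begin{document}

\begin{abstract}
We determine the weights $w$ for which singular integrals and Riesz potentials are controlled in $L^p(w)$, $1<p<\infty$, by the associated maximal functions. We first prove Muckenhoupt's conjecture that the Coifman--Fefferman inequality holds if and only if $w\in C_p$. The same class characterizes the Fefferman--Stein inequality, and both bounds are linear in the $C_p$ constant. We then characterize the weights in the Muckenhoupt--Wheeden inequality in terms of Hausdorff content. For a weakly porous set $E$, the Coifman--Fefferman inequality with the weight $\dist(\cdot,E)^{-\alpha}$ is governed by the Muckenhoupt exponent. We also find the sharp range of positive powers for which $E$ needs no porosity at small scales.
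\end{abstract}

\maketitle

\section{Introduction}

Let $1<p<\infty$ and let $w$ be a weight in $\R^n$, that is, a nonnegative locally integrable function. Our motivating examples are the powers of $d_E=\dist(\cdot,E)$, where $E\subset\R^n$. We ask when the inequalities
\begin{align}
\|T^*f\|_{L^p(w)}&\le C\|Mf\|_{L^p(w)},\label{CF}\\
\|Mf\|_{L^p(w)}&\le C\|f^\#\|_{L^p(w)},\label{FS}\\
\|\Is f\|_{L^p(w)}&\le C\|\Ms f\|_{L^p(w)}\label{MW}
\end{align}
of Coifman--Fefferman \cite{CF}, Fefferman--Stein \cite{FS72} and Muckenhoupt--Wheeden \cite{MW} hold for all bounded $f$ with compact support. Here $T^*$ is the maximal truncation of a Calder\'on--Zygmund operator, $M$ is the Hardy--Littlewood maximal operator over cubes, $f^\#$ is the sharp maximal function, and for $0<s<n$
\[
\Is f(x)=\int_{\R^n}\frac{f(y)}{|x-y|^s}\,dy,\qquad
\Ms f(x)=\sup_{Q\ni x}\frac1{\ell(Q)^s}\int_Q|f|.
\]

All three inequalities hold if $w\in A_\infty$, and the distance weights in the Muckenhoupt classes are by now known. Porous sets were treated in \cite{DILTV}, with applications to Riesz potentials and Hardy--Sobolev inequalities. Extending a one-dimensional result of Vasin, Anderson, Lehrb\"ack, Mudarra and V\"ah\"akangas \cite{ALMV} proved that $d_E^{-\alpha}\in A_1$ for some $\alpha>0$ exactly when $E$ is weakly porous. They described the range of $\alpha$ by the Muckenhoupt exponent $\Mu(E)$. The remaining classes, including $A_\infty$, were settled by G\'omez Vargas \cite{GV} and by Pasquariello and Uriarte-Tuero \cite{PU}.

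These results do not decide when the inequalities themselves hold, because $A_\infty$ is not necessary for them. Muckenhoupt \cite{Mu} showed in 1981 that \eqref{CF} for the Hilbert transform implies the weaker \emph{$C_p$ condition}: there are $C,\varepsilon>0$ such that
\begin{equation}\label{Cp}
w(F)\le C\Bigl(\frac{|F|}{|Q|}\Bigr)^{\varepsilon}\int_{\R^n}(M\chi_Q)^p\,w
\end{equation}
for all cubes $Q$ and Borel sets $F\subset Q$. He conjectured that $C_p$ is also sufficient. Sawyer \cite{Sa} extended the necessity to the Riesz transforms and proved \eqref{CF} when $w\in C_r$ for some $r>p$. Yabuta \cite{Ya} obtained the corresponding two results for \eqref{FS}. This leaves a gap, since a $C_p$ weight need not belong to any $C_r$ with $r>p$ \cite{KM}. Lerner \cite{Le20} characterized the weak type versions of \eqref{CF} and \eqref{FS} by a formally stronger condition, called $SC_p$. See also \cite{Ca,CLRT,CLPR}. To our knowledge the conjecture has remained open, even for $n=1$. We prove it in all dimensions.

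\begin{theorem}\label{t.main}
Let $1<p<\infty$ and let $w$ be a weight in $\R^n$. The following are equivalent.
\begin{enumerate}
\item[(i)] $w\in C_p$.
\item[(ii)] Inequality \eqref{CF} holds for every Calder\'on--Zygmund operator.
\item[(iii)] Inequality \eqref{CF} holds with each of the $n$ Riesz transforms in place of $T^*$.
\item[(iv)] Inequality \eqref{FS} holds.
\end{enumerate}
\end{theorem}

The proof gives a sharp quantitative bound. Let $[w]_{C_p}$ be the smallest $W\ge1$ for which \eqref{Cp} holds with $C=2$ and $\varepsilon=1/W$. This number is finite for every $w\in C_p$, as one sees by taking a weighted geometric mean of \eqref{Cp} and the trivial bound $w(F)\le\int(M\chi_Q)^pw$. We obtain \eqref{CF} and \eqref{FS} with constants $C[w]_{C_p}$, where $C$ is independent of $w$. For $r>p$, Canto \cite{Ca} had proved \eqref{CF} with a bound of order $W\log(e+W)$ in terms of a Fujii--Wilson type $C_r$ constant $W$.

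The same method applies to Riesz potentials. Lebesgue measure is then replaced by the Hausdorff content $\Hb$.

\begin{theorem}\label{t.riesz}
Let $1<p<\infty$ and $0<s<n$, and let $w$ be a weight in $\R^n$. Then \eqref{MW} holds if and only if there are $s<\beta\le n$ and $C,\varepsilon>0$ such that
\begin{equation}\label{Cpb}
w(F)\le C\Bigl(\frac{\Hb(F)}{\ell(Q)^\beta}\Bigr)^{\varepsilon}\int_{\R^n}(M\chi_Q)^{ps/n}\,w
\end{equation}
for all cubes $Q$ and Borel sets $F\subset Q$.
\end{theorem}

Conditions of this kind, with $w(Q)$ in place of the integral, were used as sufficient conditions in the weighted theory of Riesz potentials by P\'erez \cite{Pe} and by Sawyer and Wheeden \cite{SW}. We know of no earlier characterization of \eqref{MW}.

For distance weights we obtain the following consequences.

\begin{theorem}\label{t.dist}
Let $1<p<\infty$ and let $E\subset\R^n$ be a nonempty closed set.
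\begin{enumerate}
\item[(i)] Assume that $E$ is weakly porous, $\alpha\in\R$, and $w=d_E^{-\alpha}$ satisfies $\int(1+|x|)^{-np}w(x)\,dx<\infty$. Then the conditions of Theorem~\ref{t.main} hold if and only if $\alpha<\Mu(E)$.
\item[(ii)] Assume that, for some $a\ge1$, we have $a^{-1}\le\sup_Qd_E\le a$ for all cubes $Q$ of side length $a$. Let $w=d_E^\gamma$ with $\gamma>0$. Then \eqref{CF} and \eqref{FS} hold if $\gamma\ge np-n$, and \eqref{MW} holds if $\gamma\ge sp-n$.
\end{enumerate}
\end{theorem}

Part (ii) covers every periodic closed set other than $\emptyset$ and $\R^n$. Its ranges are sharp, and at $\gamma=np-n$ the weight need not satisfy Sawyer's hypothesis; see Theorem~\ref{t.example}.

Like Sawyer, we reduce the inequalities to an estimate for a Marcinkiewicz function. Two new ingredients give this estimate at the endpoint. First, the $C_p$ condition improves to a statement about the measure $(M\chi_Q)^pw\,dx$ in all of $\R^n$. Second, we build the Marcinkiewicz function from cubes along which the density increases \emph{and} the mass decreases. This prevents one concentration of mass from being counted at many levels.

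Section~\ref{s.pre} collects notation and standard facts. The two ingredients are developed in Sections~\ref{s.loc} and~\ref{s.mar}. Theorems~\ref{t.main}, \ref{t.riesz} and~\ref{t.dist} are proved in Sections~\ref{s.cf}, \ref{s.riesz} and~\ref{s.dist}, respectively. Section~\ref{s.ex} contains the example.

\section{Preliminaries}\label{s.pre}

Cubes are half-open and have sides parallel to the axes. We write $\ell(Q)$ for the side length, $aQ$ for the concentric dilate, and $w(F)=\int_Fw$. The dyadic subcubes of $Q$ form the family $\cD(Q)$, and those of side length $2^{-k}\ell(Q)$ form $\cD_k(Q)$. A \emph{dyadic grid} is a nested system of tilings of $\R^n$ by cubes of side lengths $2^k$, $k\in\Z$. We fix $3^n$ \emph{adjacent grids} such that every cube $Q$ lies in a cube of one of them with side length at most $6\ell(Q)$.

We fix $1<p<\infty$ and $0<s\le n$, and put $q=(p+1)/2$. The value $s=n$ corresponds to Theorem~\ref{t.main}. Unless stated otherwise, $C$ and $c$ are positive constants depending only on $n$, $p$ and $s$.

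A function $\nu$ from cubes to $[0,\infty)$ is \emph{superadditive} if $\sum_j\nu(Q_j)\le\nu(Q)$ for pairwise disjoint cubes $Q_j\subset Q$. We put
\[
\Ms\nu(x)=\sup_{Q\ni x}\frac{\nu(Q)}{\ell(Q)^s}.
\]
This function is lower semicontinuous. The definition applies to measures, and a function $f$ is identified with $|f|\,dx$. Thus $\mathcal M_n=M$.

The content $\Hs(F)$ is the infimum of $\sum_i\ell(Q_i)^s$ over countable covers of $F$ by cubes. For $s=n$ it is the Lebesgue outer measure. We use three standard facts.
\begin{itemize}
\item[(H1)] If $F\subset Q$ and $\Hs(F)<h$, then $F$ is covered by pairwise disjoint cubes $B_i\in\cD(Q)$ with $\sum_i\ell(B_i)^s\le Ch$.
\item[(H2)] $\Hs(\{\Ms v>\lambda\})\le C\|v\|_1/\lambda$ for $\lambda>0$.
\item[(H3)] If $F$ is compact, there is a measure $\omega$ with $\Ms\omega\le1$ and $\Hs(F)\le C\omega(F)$. This is Frostman's lemma \cite[Chapter~8]{Ma}.
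\end{itemize}

For a cube $Q$ define
\[
\rho_Q(x)=\ell(Q)+\inf_{y\in Q}|x-y|_\infty,\quad
\phi_Q=\Bigl(\frac{\ell(Q)}{\rho_Q}\Bigr)^s,\quad
\tau(Q)=\int\phi_Q^p\,w,\quad D(Q)=\frac{\tau(Q)}{\ell(Q)^s}.
\]
Since $\phi_Q$ is comparable to $(M\chi_Q)^{s/n}$, the \emph{tail} $\tau(Q)$ is comparable to the integral in \eqref{Cp} or \eqref{Cpb}. If one tail is infinite, then all are, and the right-hand sides of the corresponding norm inequalities are infinite for $f\ne0$. Theorems~\ref{t.main} and~\ref{t.riesz} are trivial in this case, and also when $w=0$. In their proofs we therefore assume that $0<\tau(Q)<\infty$ for all $Q$.

The tail is increasing in $Q$, and $w(Q)\le\tau(Q)\le\tau(5Q)\le C\tau(Q)$. If $R\subset Q$, then $\rho_R\ge\rho_Q/2$ outside $3Q$, and hence
\begin{equation}\label{far}
\int_{\R^n\setminus3Q}\phi_R^p\,w\le C\Bigl(\frac{\ell(R)}{\ell(Q)}\Bigr)^{sp}\tau(Q).
\end{equation}
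Since $q>1$, every measure $\mu$ satisfies
\begin{equation}\label{near}
\int\phi_R^p\,d\mu\le\int\phi_R^q\,d\mu\le C\sum_{i\ge0}2^{-isq}\mu(2^iR)\le C\ell(R)^s\Ms\mu(x),\qquad x\in R.
\end{equation}

Finally, let $\cP(Q)$ consist of the maximal standard dyadic cubes $P$ with $4\ell(P)\le\inf_P\rho_Q$. These cubes partition $\R^n$. As $\rho_Q$ is $1$-Lipschitz in the maximum norm,
\begin{equation}\label{shell}
4\ell(P)\le\rho_Q\le10\ell(P)\ \text{ on }P,\qquad 3\ell(P)\le\rho_Q\le11\ell(P)\ \text{ on }3P.
\end{equation}
Hence the cubes $3P$, $P\in\cP(Q)$, can be split into at most $C$ pairwise disjoint families. Let $P^*$ be the cube concentric \emph{with $Q$} of side length $50\ell(P)$. It contains $3P$, and it contains every cube $R$ such that $\rho_R(x)\le\rho_Q(x)$ for some $x\in P$. In particular $Q\subset P^*$.

\section{Localization of the $C_p$ condition}\label{s.loc}

The following condition is common to \eqref{Cp} and \eqref{Cpb}.

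\begin{definition}
Let $\eta>0$ and $0<\delta\le1$. The weight $w$ satisfies the \emph{$(\eta,\delta)$-condition} if $w(F)\le\eta\tau(Q)$ for all cubes $Q$ and Borel sets $F\subset Q$ with $\Hs(F)\le\delta\ell(Q)^s$.
\end{definition}

Since $w(Q)\le\tau(Q)$, this condition implies, for every Borel set $F\subset Q$, that
\begin{equation}\label{additive}
w(F)\le D(Q)\bigl(\eta\,\ell(Q)^s+\delta^{-1}\Hs(F)\bigr).
\end{equation}
We first remove the tail from the term containing $\eta$.

\begin{lemma}\label{l.local}
Assume the $(\eta,\delta)$-condition. For every cube $Q$ and Borel set $F\subset Q$,
\[
w(F)\le C\eta\,w(3Q)+C\delta^{-1}D(Q)\Hs(F).
\]
\end{lemma}

\begin{proof}
We may assume that $w(3Q)>0$. Let $v=w\chi_{3Q}$. By \eqref{far} and \eqref{near}, there is $C_1\ge1$ such that
\[
D(R)\le C_1\Ms v(x)+C_1D(Q),\qquad x\in R\in\cD(Q).
\]
Put $\lambda=2C_1D(Q)$, and let $\cR$ consist of the maximal cubes $R\in\cD(Q)$ with $D(R)>\lambda$. They are proper subcubes of $Q$ and lie in $\{\Ms v>D(Q)\}$. By (H1) and (H2), their union is covered by disjoint cubes $P_j\in\cD(Q)$, each meeting this union, with
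\begin{equation}\label{cover}
\lambda\sum_j\ell(P_j)^s\le Cw(3Q).
\end{equation}
If some $R\in\cR$ lies in no $P_j$, it is the union of the cubes $P_j$ inside it, and we replace these by $R$. This preserves \eqref{cover}, because $s\le n$. Now each $R\in\cR$ lies in some $P_j$, and each $P_j$ contains some $R\in\cR$. By maximality, either $P_j$ or its dyadic parent has $D\le\lambda$. Thus $D(P_j)\le2^s\lambda$.

Let $h>\Hs(F)$ and cover $F$ by cubes $B_i$ as in (H1). If $B_i$ lies in no $P_j$, then it lies in no cube of $\cR$, so $w(B_i)\le\tau(B_i)\le\lambda\ell(B_i)^s$. For the other cubes, \eqref{additive} gives
\[
w\Bigl(\bigcup_{B_i\subset P_j}B_i\Bigr)\le2^s\lambda\Bigl(\eta\,\ell(P_j)^s+\delta^{-1}\sum_{B_i\subset P_j}\ell(B_i)^s\Bigr).
\]
Summing and using \eqref{cover}, we get $w(F)\le C\eta\,w(3Q)+C\delta^{-1}\lambda h$. Now let $h\to\Hs(F)$.
\end{proof}

The localized estimate can be summed over all scales around $Q$.

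\begin{lemma}\label{l.tail}
Assume the $(\eta,\delta)$-condition. There is $C_2=C_2(n,p,s)$ such that, for every cube $Q$ and every Borel set $F\subset\R^n$,
\[
\int_F\phi_Q^p\,w\le C_2\biggl(\eta+\frac1\delta\sum_{P\in\cP(Q)}\frac{\Hs(F\cap P)}{\ell(P)^s}\biggr)\tau(Q).
\]
\end{lemma}

\begin{proof}
Let $P\in\cP(Q)$ and $b=(\ell(Q)/\ell(P))^s$. By \eqref{shell}, $\phi_Q$ is comparable to $b$ on $3P$, and $\rho_Q\le10\rho_P$ everywhere. The latter gives $b^p\tau(P)\le C\tau(Q)$. Lemma~\ref{l.local}, applied in $P$, now yields
\[
\int_{F\cap P}\phi_Q^p\,w\le C\eta\int_{3P}\phi_Q^p\,w+\frac C\delta\,\frac{\Hs(F\cap P)}{\ell(P)^s}\,\tau(Q).
\]
Sum over $P$, using the bounded overlap of the cubes $3P$.
\end{proof}

From now on we write $\eta_0=1/(4C_2)$.

\section{Marcinkiewicz functions}\label{s.mar}

Let $\nu$ be superadditive, and write $N=\Ms\nu$ and $J=\int N^pw$. We assume that $J<\infty$, since otherwise the weighted estimates below are trivial. If $\nu(Q)>0$, the \emph{level} of $Q$ is the integer $k(Q)$ with
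\[
2^{k(Q)}<\nu(Q)\ell(Q)^{-s}\le2^{k(Q)+1}.
\]
We also put $g_Q=\nu(Q)\rho_Q^{-s}$. Then $g_Q\le N$, because $Q\cup\{x\}$ lies in cubes of side length arbitrarily close to $\rho_Q(x)$.

\begin{definition}
A finite family $\cF$ of cubes from one dyadic grid, each with $\nu(Q)>0$, is \emph{lacunary} if
\[
k(R)>k(Q)\quad\text{and}\quad\nu(R)\le\tfrac12\nu(Q)\qquad\text{whenever }R,Q\in\cF\text{ and }R\subsetneq Q.
\]
\end{definition}

The weak type estimate in the next lemma follows the Calder\'on--Zygmund argument of \cite{FS71}.

\begin{lemma}\label{l.weak}
Let $\cF$ be lacunary, let $P$ be any cube, and let $\cF_P=\{R\in\cF:R\subset P\}$. Then, for all $\lambda>0$,
\[
\sum_{R\in\cF_P}\nu(R)^q\le C\nu(P)^q\qquad\text{and}\qquad
\Hs\Bigl(\Bigl\{\sum_{R\in\cF_P}g_R^q\ge\lambda^q\Bigr\}\Bigr)\le\frac{C\nu(P)}\lambda.
\]
\end{lemma}

\begin{proof}
The cubes with exactly $i$ strict ancestors in $\cF_P$ are disjoint and satisfy $\nu(R)\le2^{-i}\nu(P)$. They contribute at most $2^{-i(q-1)}\nu(P)^q$ to the first sum. This proves the first estimate.

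The set in the second estimate is compact. By (H3), it suffices to bound its $\omega$-measure when $\Ms\omega\le1$. Call $R\in\cF_P$ \emph{low} if $\nu(R)\le\lambda\ell(R)^s$. Cubes of equal level are disjoint, so \eqref{near} gives
\[
\sum_{R\text{ low}}\int g_R^q\,d\omega\le C\sum_{R\text{ low}}\Bigl(\frac{\nu(R)}{\ell(R)^s}\Bigr)^{q-1}\nu(R)
\le C\sum_{2^k<\lambda}2^{k(q-1)}\nu(P)\le C\lambda^{q-1}\nu(P).
\]
Let $B_i$ be the maximal cubes among those that are not low. Let $B_i'\supset B_i$ be the concentric cube with $\ell(B_i')^s=\nu(B_i)/\lambda$. Then $\omega(\bigcup_i3B_i')\le C\nu(P)/\lambda$. Outside $3B_i'$, the first estimate gives
\[
\sum_{R\in\cF_{B_i}}g_R^q\le C\nu(B_i)^q\rho_{B_i'}^{-sq}=C\lambda^q\phi_{B_i'}^q.
\]
By \eqref{near}, the $\omega$-integral of the right-hand side is at most $C\lambda^{q-1}\nu(B_i)$. Sum over $i$ and apply Chebyshev's inequality outside $\bigcup_i3B_i'$.
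\end{proof}

The following estimate is the core of the paper.

\begin{theorem}\label{t.marc}
Assume the $(\eta_0,\delta)$-condition. If $\cF$ is lacunary, then
\[
\sum_{Q\in\cF}\Bigl(\frac{\nu(Q)}{\ell(Q)^s}\Bigr)^p\tau(Q)=\int\sum_{Q\in\cF}g_Q^p\,w\le C\delta^{-p}J.
\]
\end{theorem}

\begin{proof}
For each $Q$ we remove a set that carries at most half of $\int g_Q^pw$. We then bound what remains of the sum pointwise. Let $\sigma=(p-q)/(2q)$ and let $K\ge1$ be chosen below. For $Q\in\cF$ put
\[
S_Q(x)=\Bigl(\sum_{R\in\cF:\ \rho_R(x)\le\rho_Q(x)}g_R(x)^q\Bigr)^{1/q},\qquad
X_Q=\bigl\{S_Q>KN(N/g_Q)^\sigma\bigr\}.
\]

Fix $Q\in\cF$, and let $x\in P\in\cP(Q)$. All cubes occurring in $S_Q(x)$ lie in $P^*$, and $N(x)\ge c\nu(P^*)\ell(P)^{-s}$. A cube $R\not\subset3P$ has $\rho_R(x)\ge\ell(P)$. The first estimate of Lemma~\ref{l.weak}, applied in $P^*$, therefore gives
\[
S_Q(x)\le\Bigl(\sum_{R\in\cF_{3P}}g_R(x)^q\Bigr)^{1/q}+C_3N(x).
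\]
Assume that $K\ge2C_3$. Since $g_Q\le N$, and $g_Q\le\nu(Q)\ell(P)^{-s}$ on $P$, we have on $X_Q\cap P$
\[
\Bigl(\sum_{R\in\cF_{3P}}g_R^q\Bigr)^{1/q}\ge\frac K2N^{1+\sigma}g_Q^{-\sigma}\ge cK\frac{\nu(P^*)^{1+\sigma}}{\nu(Q)^\sigma\ell(P)^s}.
\]
By the second estimate of Lemma~\ref{l.weak},
\[
\frac{\Hs(X_Q\cap P)}{\ell(P)^s}\le\frac CK\,\frac{\nu(3P)\,\nu(Q)^\sigma}{\nu(P^*)^{1+\sigma}}.
\]

For $j\ge0$, consider the cubes $P\in\cP(Q)$ with $2^j\le\nu(P^*)/\nu(Q)<2^{j+1}$. The cubes $P^*$ are nested, so any finitely many of these cubes $3P$ lie in the largest of the corresponding $P^*$. They also split into at most $C$ disjoint families. By superadditivity, their masses $\nu(3P)$ sum to at most $C2^j\nu(Q)$. Hence
\[
\sum_{P\in\cP(Q)}\frac{\Hs(X_Q\cap P)}{\ell(P)^s}\le\frac CK\sum_{j\ge0}2^{-j\sigma}\le\frac CK.
\]
Take $K=C/\delta$ with $C$ sufficiently large. Lemma~\ref{l.tail} gives $\int_{X_Q}g_Q^pw\le\frac12\int g_Q^pw<\infty$, and so
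\begin{equation}\label{absorb}
\int\sum_{Q\in\cF}g_Q^p\,w\le2\int\sum_{Q\in\cF}g_Q^p\,\chi_{\R^n\setminus X_Q}\,w.
\end{equation}

Now fix $x$ with $N(x)<\infty$. For $j\ge0$, let $\cF^j$ consist of the cubes $Q\in\cF$ with $x\notin X_Q$ and $2^{-j-1}<g_Q(x)/N(x)\le2^{-j}$. If $\cF^j\ne\emptyset$, choose $Q\in\cF^j$ with the largest value of $\rho_Q(x)$. Then
\[
\sum_{R\in\cF^j}g_R(x)^p\le\bigl(2^{-j}N(x)\bigr)^{p-q}S_Q(x)^q\le K^q\,2^{-j(p-q)}\,2^{(j+1)\sigma q}N(x)^p.
\]
Since $\sigma q<p-q$, the sum over $j$ is at most $CK^qN(x)^p\le C\delta^{-p}N(x)^p$. Inserting this in \eqref{absorb} completes the proof.
\end{proof}

We next extract lacunary families from an arbitrary one. Let $\cS$ be a finite family of cubes from one dyadic grid, each with $\nu(Q)>0$, and put
\[
\mathcal A_\cS\nu=\sum_{Q\in\cS}\frac{\nu(Q)}{\ell(Q)^s}\chi_Q,\qquad
u(Q)=\max\{k(P):P\in\cS,\ P\supseteq Q\}-k(Q).
\]
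Let $\cS_{k,u}$ consist of the cubes $Q\in\cS$ with $k(Q)=k$ and $u(Q)=u$. Those with exactly $t$ strict ancestors in $\cS_{k,u}$ form a disjoint family $\cS^t_{k,u}$, whose union we denote by $F^t_{k,u}$. Put $t_0=\lceil2/s\rceil$.

\begin{lemma}\label{l.extract}
Assume the $(\eta_0,\delta)$-condition. For every $u\ge0$,
\[
\sum_{k\in\Z}2^{kp}\sum_{Q\in\cS^{t_0}_{k,u}}\tau(Q)\le C\delta^{-p}J.
\]
\end{lemma}

\begin{proof}
By Theorem~\ref{t.marc}, it suffices to show that $\bigcup_k\cS^{t_0}_{k,u}$ is lacunary. Among cubes with the same value of $u$, the level cannot decrease on passing to a subcube, because $k+u$ is a maximum over ancestors.

Let $R\subsetneq Q$ belong to the union. They cannot lie in the same disjoint family, so $k(R)>k(Q)$. Let $R'$ be the largest cube of $\cS_{k(R),u}$ containing $R$. It cannot contain $Q$, since $k(R')>k(Q)$. Thus $R'\subset Q$. As $\ell(R')\ge2^{t_0}\ell(R)$,
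\[
\nu(Q)\ge\nu(R')>2^{k(R)}\cdot4\ell(R)^s\ge2\nu(R).\qedhere
\]
\end{proof}

\begin{lemma}\label{l.sum}
Let $A\ge1$ and $a>0$, and let $t_1\ge2p/a$ be an integer. Assume that
\begin{equation}\label{decay}
\sum_{k\in\Z}2^{kp}w(F^t_{k,u})\le Ae^{-at}J\qquad\text{for all integers }u\ge0\text{ and }t\ge t_1.
\end{equation}
Then $\int(\mathcal A_\cS\nu)^pw\le CAt_1^pJ$.
\end{lemma}

\begin{proof}
Let $t\ge t_1$ be an integer and suppose that $2^m<N(x)\le2^{m+1}$. Every $Q\in\cS$ containing $x$ has $k(Q)+u(Q)\le m$. It therefore belongs to some $\cS_{m-j,u}$ with $0\le u\le j$. If $x$ lies in none of the sets $F^{(j+1)t}_{m-j,u}$, $0\le u\le j$, then
\[
\mathcal A_\cS\nu(x)\le\sum_{j\ge0}2^{m-j+1}(j+1)^2t\le24tN(x).
\]
Consequently,
\[
\int_{\{\mathcal A_\cS\nu>24tN\}}N^pw\le\sum_{m\in\Z}2^{(m+1)p}\sum_{0\le u\le j}w\bigl(F^{(j+1)t}_{m-j,u}\bigr)
\le AJ\sum_{j\ge1}j(2^pe^{-at})^j\le CAe^{-at}J.
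\]
Using this for $t=it_1$, $i\ge1$, we obtain
\[
\int(\mathcal A_\cS\nu)^pw\le(24t_1)^p\Bigl(1+CA\sum_{i\ge1}(i+1)^pe^{-2pi}\Bigr)J.\qedhere
\]
\end{proof}

\section{$C_p$ implies the Coifman--Fefferman inequality}\label{s.cf}

In this section $s=n$, $w\in C_p$ and $W=[w]_{C_p}$. Then $w$ satisfies the $(C\delta^{1/W},\delta)$-condition for every $0<\delta\le1$. In particular it satisfies the $(\eta_0,e^{-CW})$-condition. Theorem~\ref{t.marc} and Lemma~\ref{l.extract} thus hold with constants $e^{CW}$. The next lemma lets us recover a linear bound in $W$.

\begin{lemma}\label{l.union}
Let $Q_1,\dots,Q_m$ be disjoint cubes of a dyadic grid and let $0<\theta\le1$. If a Borel set $F\subset\bigcup_jQ_j$ satisfies $|F\cap Q_j|\le\theta|Q_j|$ for all $j$, then
\[
w(F)\le C\theta^{1/(2W)}w\Bigl(\bigcup_j5Q_j\Bigr)+e^{CW}\theta^{1/2}\sum_j\tau(Q_j).
\]
\end{lemma}

\begin{proof}
Consider the maximal cubes $R$ of the grid such that $5R\subset5Q_j$ for some $j$. Each $Q_j$ lies in one of them. Let $\cR$ be the finite family of those that contain some $Q_j$. Then $\cR$ covers $F$, and $|F\cap R|\le\theta|R|$ for $R\in\cR$.

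Let $r(x)$ be the largest of the distances, in the maximum norm, from $x$ to the sets $\R^n\setminus5Q_j$. If $R\in\cR$ and $x\in3R$, then $r(x)\ge\ell(R)$, and maximality gives $r(x)\le10\ell(R)$. Hence the cubes $3R$ have bounded overlap. Lemma~\ref{l.local} with $\delta=\theta^{1/2}$ yields
\[
w(F)\le C\theta^{1/(2W)}w\Bigl(\bigcup_j5Q_j\Bigr)+C\theta^{1/2}\sum_{R\in\cR}\tau(R).
\]
The cubes of $\cR$ inside $5Q_j$ are disjoint, so they form a lacunary family for the measure $\chi_{5Q_j}\,dx$. By Theorem~\ref{t.marc}, their tails sum to at most $e^{CW}\int(M\chi_{5Q_j})^pw$. This integral is at most $C\tau(Q_j)$, and the claim follows.
\end{proof}

A family $\cS$ in a dyadic grid is \emph{$\Lambda$-Carleson} if $\sum_{R\in\cS,\,R\subset Q}|R|\le\Lambda|Q|$ for all $Q\in\cS$. Such families were used in the study of $C_r$ weights, $r>p$, in \cite{CLRT,CLPR}.

\begin{theorem}\label{t.sparse}
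If $w\in C_p$, $\nu$ is superadditive and $\cS$ is $\Lambda$-Carleson, then
\[
\Bigl\|\sum_{Q\in\cS}\frac{\nu(Q)}{|Q|}\chi_Q\Bigr\|_{L^p(w)}\le C(n,p,\Lambda)\,[w]_{C_p}\,\|\mathcal M_n\nu\|_{L^p(w)}.
\]
\end{theorem}

\begin{proof}
By monotone convergence we may assume that $\cS$ is finite and that $\nu>0$ on $\cS$. Let $Q\in\cS^{t_0}_{k,u}$, and for $t\ge t_0$ put $b_t=\sum_{i\ge t}|F^i_{k,u}\cap Q|$. The Carleson condition gives $b_{t_0}\le\Lambda|Q|$ and $b_t\le\Lambda(b_t-b_{t+1})$. Hence
\[
|F^t_{k,u}\cap Q|\le\Lambda(1-1/\Lambda)^{t-t_0}|Q|\le e^{-t/(2\Lambda)}|Q|,\qquad t\ge C(n,\Lambda).
\]
Moreover $N>5^{-n}2^k$ on $5Q$. Lemmas~\ref{l.union} and~\ref{l.extract} give, for these $t$,
\begin{align*}
\sum_k2^{kp}w(F^t_{k,u})&\le Ce^{-t/(4\Lambda W)}\sum_k2^{kp}w(\{N>5^{-n}2^k\})+e^{CW}e^{-t/(4\Lambda)}J\\
&\le\bigl(Ce^{-t/(4\Lambda W)}+e^{CW-t/(4\Lambda)}\bigr)J.
\end{align*}
Thus Lemma~\ref{l.sum} applies with $A=C$, $a=1/(8\Lambda W)$ and $t_1\le C(n,p,\Lambda)W$.
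\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main}]
Clearly (ii) implies (iii). That (iii) implies (i) is the theorem of Muckenhoupt \cite{Mu} for $n=1$ and of Sawyer \cite{Sa} in general. That (iv) implies (i) is due to Yabuta \cite{Ya}. It remains to derive (ii) and (iv) from (i). Let $f$ be bounded with compact support.

We use the sparse domination theorem \cite{La,HRT}. It states that, for a Calder\'on--Zygmund operator with a Dini continuous kernel, there are $\Lambda(n)$-Carleson families $\cS_1,\dots,\cS_{3^n}$, each in a dyadic grid, such that almost everywhere
\[
T^*f\le C(n,T)\sum_i\sum_{Q\in\cS_i}\Bigl(\frac1{|Q|}\int_Q|f|\Bigr)\chi_Q.
\]
Hence (ii) follows from Theorem~\ref{t.sparse} with $\nu=|f|\,dx$.

For (iv), take $\nu(Q)=\inf_b\int_Q|f-b|$, where $b$ ranges over constants. This function is superadditive and $\mathcal M_n\nu\le f^\#$. If $f_Q$ denotes the mean of $f$ over $Q$, then
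\[
\osc(Q):=\frac1{|Q|}\int_Q|f-f_Q|\le\frac{2\nu(Q)}{|Q|}.
\]
We use a standard stopping argument; compare \cite{Le10}. Fix a dyadic grid and select all its cubes of side length $2^m$. Inside each selected cube $Q$, select the maximal dyadic cubes on which the mean of $|f-f_Q|$ exceeds $2\osc(Q)$, and continue inductively. The new cubes $Q'$ occupy at most half of $Q$, and $|f_{Q'}-f_Q|\le2^{n+1}\osc(Q)$. The selected family $\cS$ is therefore $2$-Carleson.

Let $R\ni x$ be a cube of the grid with $\ell(R)\le2^m$. Telescoping along the selected cubes that contain $R$ gives
\[
\frac1{|R|}\int_R|f|-2^{-mn}\|f\|_1\le C\sum_{Q\in\cS}\frac{\nu(Q)}{|Q|}\chi_Q(x).
\]
Take the positive part and the supremum over $R$, apply Theorem~\ref{t.sparse}, and let $m\to\infty$. By monotone convergence, the dyadic maximal function of $f$ has $L^p(w)$ norm at most $CW\|f^\#\|_{L^p(w)}$. Summing over the adjacent grids proves (iv).
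\end{proof}

\begin{remark}
The linear dependence on $[w]_{C_p}$ in \eqref{CF} cannot be improved. Let $n=1$ and $w(x)=|x|^{\varepsilon-1}$ with $0<\varepsilon<1/2$. Then $w(F)\le C(|F|/|Q|)^\varepsilon w(Q)$ for $F\subset Q$, so $[w]_{C_p}\le C/\varepsilon$. For $f=\chi_{[0,1]}$ we have $\int(Mf)^pw\le C/\varepsilon$, while the Hilbert transform satisfies $\int|Hf|^pw\ge c\varepsilon^{-p-1}$.
\end{remark}

\section{Riesz potentials}\label{s.riesz}

In this section $0<s<n$. Constants may also depend on the parameters in whichever of \eqref{MW} and \eqref{Cpb} is assumed.

\begin{lemma}\label{l.suff}
Condition \eqref{Cpb}, with $s<\beta\le n$, implies \eqref{MW}.
\end{lemma}

\begin{proof}
For $F\subset Q$ we have $\Hb(F)\le\ell(Q)^{\beta-s}\Hs(F)$. Hence the $(\eta_0,\delta)$-condition holds for some $\delta$. Let $\nu=|f|\,dx$, and let $\cS$ be any finite family of cubes of positive mass in a dyadic grid.

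Let $Q\in\cS^{t_0}_{k,u}$ and $t\ge t_0$. The cubes $R\in\cS^t_{k,u}$ inside $Q$ satisfy
\[
\ell(R)\le2^{t_0-t}\ell(Q),\qquad\sum_R\ell(R)^s\le2^{-k}\nu(Q)\le2\ell(Q)^s.
\]
By \eqref{Cpb}, $w(F^t_{k,u}\cap Q)\le C2^{-t(\beta-s)\varepsilon}\tau(Q)$. Lemma~\ref{l.extract} now gives \eqref{decay}, and Lemma~\ref{l.sum} gives $\|\mathcal A_\cS\nu\|_{L^p(w)}\le C\|\Ms f\|_{L^p(w)}$. By monotone convergence, $\cS$ may be the whole grid. Finally,
\[
|x-y|^{-s}\le C\sum_Q\ell(Q)^{-s}\chi_Q(x)\chi_Q(y),
\]
where $Q$ ranges over the adjacent grids. This proves \eqref{MW}.
\end{proof}

For the converse we need test functions with a logarithmically large potential. They play the role of the Coifman--Rochberg functions $\log Mf$ in the theory of BMO.

\begin{lemma}\label{l.test}
For every integrable $f\ge0$ there is $g\ge0$ such that
\[
\Is g\ge\log^+\Ms f\qquad\text{and}\qquad\Ms g\le C\min\{1,\Ms f\}.
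\]
\end{lemma}

\begin{proof}
Let $\mu=6^sf\,dx$ and let $\cD$ be one of the adjacent grids. For $i\ge0$, let $\cG_i$ consist of the maximal cubes $R\in\cD$ with $\mu(R)>2^i\ell(R)^s$. Put
\[
g_\cD=\sum_{i\ge0}\sum_{R\in\cG_i}\ell(R)^{s-n}\chi_R.
\]
Each term has potential at least $c$ on its cube. If $\Ms f(x)>2^i$, then $x$ lies in a cube of $\cG_i$ for one of the grids. Hence $g=C\sum_\cD g_\cD$ has the first property.

Let $B\in\cD$ and $b=\sup\{\mu(R)\ell(R)^{-s}:R\in\cD,\ R\supseteq B\}$. A cube of $\cG_i$ can lie strictly inside $B$ only if $2^i\ge b$. The contribution of all such cubes to $\int_Bg_\cD$ is therefore at most
\[
\sum_{i:\ 2^i\ge\max\{1,b\}}2^{-i}\mu(B)\le2\min\{1,b\}\,\ell(B)^s.
\]
A cube $R\in\cG_i$ can contain $B$ only if $b>1$. By maximality $\mu(R)\le2^{i+s}\ell(R)^s$, so each $R$ occurs for at most $n+1$ values of $i$. As $s<n$, these cubes contribute at most
\[
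C|B|\sum_{R\in\cD,\ R\supseteq B}\ell(R)^{s-n}\le C\ell(B)^s.
\]
Thus $\int_Bg_\cD\le C\min\{1,b\}\ell(B)^s$.

Any cube $Q\ni x$ is covered by at most $2^n$ cubes $B\in\cD$ that meet $Q$ and satisfy $\ell(Q)\le\ell(B)<2\ell(Q)$. For these, $b\le C\Ms f(x)$, since $x\in3R$ whenever $R\supseteq B$. This proves the second property.
\end{proof}

\begin{lemma}\label{l.energy}
Assume \eqref{MW}. There is $0<\varepsilon<1$ such that, for every cube $P$,
\[
\int_P\bigl(\Is(w\chi_{3P})\bigr)^\varepsilon w\le Cw(5P)D(P)^\varepsilon.
\]
\end{lemma}

\begin{proof}
By monotone convergence, \eqref{MW} holds for all nonnegative measurable functions. Put
\[
f=\frac{w\chi_{3P}}{D(P)},\qquad N=\Ms f,\qquad\Psi(\lambda)=\int\min\{1,N/\lambda\}^p\,w.
\]
Outside $5P$ we have $N\le C\phi_P\,w(3P)/\tau(P)$. Since $w(3P)\le C\tau(P)$,
\[
\Psi(1)\le w(5P)+Cw(3P)^p\tau(P)^{1-p}\le Cw(5P).
\]

Apply \eqref{MW} to the function that Lemma~\ref{l.test} associates with $f/\lambda$. For $L>1$ this gives $w(\{N>L\lambda\})\le C(\log L)^{-p}\Psi(\lambda)$. On $\{N\le L\lambda\}$ we have $N/(4L\lambda)\le\frac14\min\{1,N/\lambda\}$. Therefore, for a large fixed $L$,
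\[
\Psi(4L\lambda)\le\bigl(C(\log L)^{-p}+4^{-p}\bigr)\Psi(\lambda)\le\tfrac12\Psi(\lambda).
\]
Iterating, we find $0<\kappa\le1$, independent of $P$, such that
\begin{equation}\label{psi}
w(\{N>\lambda\})\le\Psi(\lambda)\le C\lambda^{-\kappa}w(5P),\qquad\lambda\ge1.
\end{equation}

Let $\lambda\ge1$ and $G=\{x\in3P:N(x)\le\lambda\}$. Every cube $R$ meeting $G$ has $\int_Rf\le\lambda\ell(R)^s$, so $\Ms(f\chi_G)\le\min\{\lambda,N\}$. The symmetry of the kernel, H\"older's inequality and \eqref{MW} give
\[
\int_G(\Is f)\,w=\int_{3P}\Is(f\chi_G)\,w\le C\lambda\Psi(\lambda)^{1/p}w(3P)^{1-1/p}\le C\lambda w(5P).
\]
Together with \eqref{psi}, this yields $w(\{x\in P:\Is f(x)>\lambda^2\})\le C\lambda^{-\kappa}w(5P)$. The claim follows with $\varepsilon=\kappa/4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.riesz}]
In view of Lemma~\ref{l.suff}, we assume \eqref{MW} and prove \eqref{Cpb}. Fix a cube $Q$. Extend $\cD_k(Q)$ periodically to a tiling $\mathcal T_k$ of $\R^n$, and let $R_k(x)$ be the tile containing $x$. With $\varepsilon$ from Lemma~\ref{l.energy}, put
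\[
\Phi_k=\int D(R_k(x))^\varepsilon\,\phi_Q(x)^{2p}\,w(x)\,dx,\qquad k\ge0.
\]
Since tails are monotone, $\Phi_{k+1}\le2^s\Phi_k$. If $x\in P\in\mathcal T_0$, then for all $y$
\[
\rho_Q(y)\le\rho_Q(x)+\rho_P(y)\le2\rho_Q(x)\rho_P(y)/\ell(Q).
\]
Hence $D(P)\le C\phi_Q(x)^{-p}D(Q)$, and so $\Phi_0\le CD(Q)^\varepsilon\tau(Q)$.

Let $x\in P\in\mathcal T_k$ and $\ell_j=2^{-j}\ell(P)$. We have $\rho_{R_{k+j}(x)}(y)\ge\max\{\ell_j,|x-y|_\infty\}$. Since $p>1$,
\[
\sum_{j\ge1}\ell_j^{-s}\min\{1,\ell_j/|x-y|_\infty\}^{sp}\le C|x-y|^{-s}.
\]
Using this for $y\in3P$, and \eqref{far} outside $3P$, we obtain
\[
\sum_{j\ge1}D(R_{k+j}(x))\le C\Is(w\chi_{3P})(x)+CD(P).
\]
By H\"older's inequality for sums and Lemma~\ref{l.energy}, for every integer $L\ge1$,
\[
\sum_{j=1}^L\Phi_{k+j}\le CL^{1-\varepsilon}\sum_{P\in\mathcal T_k}\bigl(\sup_P\phi_Q^{2p}\bigr)\,w(5P)\,D(P)^\varepsilon\le CL^{1-\varepsilon}\Phi_k.
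\]
The last step holds because $\phi_Q$ is comparable to a constant on $5P$, and $D$ has comparable values on the $5^n$ tiles in $5P$.

Fix $L$ with $CL^{-\varepsilon}\le1/2$. For every $k$ there is then $1\le j\le L$ with $\Phi_{k+j}\le\Phi_k/2$. It follows that $\Phi_k\le C2^{-k/L}\Phi_0$. As $\phi_Q=1$ on $Q$ and $w(R)\le\tau(R)$,
\begin{equation}\label{RH}
\sum_{R\in\cD_k(Q)}w(R)^{1+\varepsilon}\le C2^{-k(s\varepsilon+1/L)}\tau(Q)^{1+\varepsilon}.
\end{equation}

Choose $s<\beta\le n$ with $(\beta-s)\varepsilon<1/L$. Let $F\subset Q$ and $h>\Hb(F)/\ell(Q)^\beta$. By (H1) with exponent $\beta$, the set $F$ has a cover that contains at most $Ch2^{k\beta}$ cubes from each $\cD_k(Q)$. H\"older's inequality and \eqref{RH} give
\[
w(F)\le C\tau(Q)\sum_{k\ge0}\bigl(h^\varepsilon\,2^{k(\beta\varepsilon-s\varepsilon-1/L)}\bigr)^{1/(1+\varepsilon)}\le Ch^{\varepsilon/(1+\varepsilon)}\tau(Q).
\]
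This proves \eqref{Cpb}.
\end{proof}

\section{Distance weights}\label{s.dist}

We use weak porosity only through the following results of \cite[Theorems~1.1--1.3]{ALMV}. If $E$ is weakly porous, then $\Mu(E)>0$, and $d_E^{-\alpha}\in A_1$ exactly when $0\le\alpha<\Mu(E)$. For $1<r<\infty$, we have $d_E^{-\alpha}\in A_r$ exactly when $(1-r)\Mu(E)<\alpha<\Mu(E)$.

The next lemma extends \cite[Lemma~2.3]{ALMV} from $A_p$ to $C_p$.

\begin{lemma}\label{l.A1}
Let $s=n$ and assume that $w\in C_p$ has finite tails. If $w^\theta\in A_1$ for some $\theta>0$, then $w\in A_1$.
\end{lemma}

\begin{proof}
Fix a cube $Q$ and let $m=\essinf_Qw>0$. Put $F=\{w>Km\phi_Q^{q-p}\}$, where $K\ge1$. For $P\in\cP(Q)$, the $A_1$ condition on $P^*\supset Q$ gives $\int_Pw^\theta\le Cm^\theta|P|$. Here and below, constants may depend on $w$ and $\theta$, but not on $Q$. By Chebyshev's inequality,
\[
\frac{|F\cap P|}{|P|}\le CK^{-\theta}\Bigl(\frac{\ell(Q)}{\ell(P)}\Bigr)^{n\theta(p-q)}.
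\]
There are boundedly many cubes $P$ of each size, and $\ell(P)\ge\ell(Q)/10$. These ratios therefore sum to at most $CK^{-\theta}$. For a large $K$ independent of $Q$, Lemma~\ref{l.tail} gives $\int_F\phi_Q^pw\le\tau(Q)/2$. Hence
\[
w(Q)\le\tau(Q)\le2\int_{\R^n\setminus F}\phi_Q^p\,w\le2Km\int\phi_Q^q\,dx\le CKm|Q|.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.dist}]
We begin with (i). If $\alpha<\Mu(E)$, then $w\in A_r$ for large $r$, and so $w\in C_p$. Conversely, let $w\in C_p$. We may assume that $\alpha>0$. A small positive power of $w$ belongs to $A_1$, so $w\in A_1$ by Lemma~\ref{l.A1}. Thus $\alpha<\Mu(E)$.

For (ii), let $0<s\le n$ and $\gamma\ge sp-n$. Constants may now depend on $a$ and $\gamma$. By Theorems~\ref{t.main} and~\ref{t.riesz}, the latter with $\beta=n$, it suffices to prove that
\begin{equation}\label{sup}
|Q|\sup_Qw\le C\tau(Q)\qquad\text{for all cubes }Q.
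\end{equation}
The weight is bounded. Since $d_E$ is $1$-Lipschitz, every cube of side length $a$ has $w$-measure at least $c$. This gives \eqref{sup} when $\ell(Q)\ge a$.

If $\ell(Q)<a$, the same lower bound gives $\tau(Q)\ge c\ell(Q)^{sp}$. When $\sup_Qd_E\le2\diam(Q)$, it follows that
\[
|Q|\sup_Qw\le C\ell(Q)^{n+\gamma}\le C\ell(Q)^{sp}\le C\tau(Q).
\]
Otherwise $w$ is comparable to a constant on $Q$, and \eqref{sup} follows from $w(Q)\le\tau(Q)$.
\end{proof}

\section{A distance weight in $C_p$ but in no smaller class}\label{s.ex}

The following construction adapts the example of Kahanp\"a\"a and Mejlbro \cite{KM} to distance functions. For $j\ge3$ let
\[
r_j=4^{-j},\qquad h_j=2^{-j^2},\qquad x_j=(4r_j,0,\dots,0),
\]
and let $Y_j=\{x:h_j\le|x-x_j|_\infty\le r_j\}$. Define
\[
E=\Z^n+\Bigl(\{0\}\cup\bigcup_{j\ge3}\bigl(Y_j\cap2^{-j^3}\Z^n\bigr)\Bigr).
\]
This set is countable, closed and periodic.

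\begin{theorem}\label{t.example}
Let $E$ be as above, let $1<p<\infty$, and let $w=d_E^\gamma$ with $\gamma>0$. The conditions of Theorem~\ref{t.main} hold if and only if $\gamma\ge np-n$. Inequality \eqref{MW} holds if and only if $\gamma\ge sp-n$. In particular,
\[
d_E^{\,np-n}\in C_p\setminus\bigcup_{r>p}C_r.
\]
\end{theorem}

\begin{proof}
The sufficiency is Theorem~\ref{t.dist}(ii). Suppose that $0<s\le n$ and $n+\gamma<sp$. Let $F_j$ be the cube with center $x_j$ and side length $2h_j$, and let $Q_j=jF_j$. The interior of $F_j$ does not meet $E$, so $w(F_j)\ge ch_j^{n+\gamma}$. Constants here may depend on $\gamma$.

We have $d_E\le C2^{-j^3}$ on $Y_j$. Moreover, $w$ is bounded and $\rho_{Q_j}(x)\ge|x-x_j|_\infty$. Since $sp>n+\gamma$,
\[
\tau(Q_j)\le w(F_j)+C2^{-\gamma j^3}+C(jh_j)^{sp}r_j^{n-sp}\le2w(F_j)
\]
for all large $j$. On the other hand, $\Hb(F_j)/\ell(Q_j)^\beta\le j^{-\beta}\to0$ for every $0<\beta\le n$. Hence \eqref{Cp} fails if $s=n$, and \eqref{Cpb} fails if $s<n$. The claims follow from Theorems~\ref{t.main} and~\ref{t.riesz}.
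\end{proof}

\end{document}
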